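\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sone}{\mathbb{S}^{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Compositions of two removable weldings]{Every circle homeomorphism is the composition of two removable weldings}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every orientation-preserving circle homeomorphism is a composition of two conformal weldings whose curves bound John disks, with an absolute John constant. Both curves are therefore conformally removable and are determined by their weldings. This strengthens a theorem of Rodriguez, whose factors are weldings of flexible, non-removable curves. The main tool is a weak form of quasisymmetry. It is sufficient for welding, and one change of variable achieves it for any countable family of homeomorphisms.
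\end{abstract}

\maketitle

\section{Introduction}

A Jordan curve $\gamma$ divides the Riemann sphere $\C_\infty$ into two domains $\Omega$ and $\Omega^*$. Conformal maps $f\colon\D\to\Omega$ and $g\colon\D^*=\C_\infty\setminus\overline\D\to\Omega^*$ extend homeomorphically to the closed disks, and $h=g^{-1}\circ f\colon\Sone\to\Sone$ is called a \textit{conformal welding} of $\gamma$. All circle homeomorphisms in this paper preserve orientation.

Quasisymmetric maps are weldings by a theorem of Pfluger \cite{Pf}, and their curves are the quasicircles. Oikawa \cite{Oi} found homeomorphisms that are not weldings, and Vainio \cite{Va} showed that a composition of weldings need not be one. Rodriguez \cite{R1} proved that every circle homeomorphism is in fact a composition of two weldings. His factors are log-singular, so by work of Bishop \cite{Bi} their curves are flexible. Such a welding says almost nothing about its curve: it is realized by curves of every Hausdorff dimension in $[1,2]$, and by curves of positive area \cite{R2}.

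We show that the factors can be taken from a rigid class with uniform geometry. A Jordan domain $\Omega$ is a \textit{$C$-John disk} if every $w\in\Omega$ can be joined to a fixed $w_0\in\Omega$ by an arc $\tau\subset\Omega$ with
$$\diam\tau[w,w']\le C\dist(w',\partial\Omega)\qquad\text{for all }w'\in\tau.$$
Distances in $\C_\infty$ are spherical. A Jordan curve is a quasicircle exactly when both of its sides are John disks \cite{NV}. We call $h=g^{-1}\circ f$ a \textit{$C$-John welding} if $f(\D)$ is a $C$-John disk.

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ such that every circle homeomorphism $\phi$ can be written as $\phi=h_2\circ h_1^{-1}$, where $h_1$ and $h_2$ are $C_0$-John weldings.
\end{theorem}

The inverse of a welding is a welding of the reflected curve. Recall that $\gamma$ is \textit{conformally removable} if every homeomorphism of $\C_\infty$ that is conformal off $\gamma$ is a M\"obius map. Known properties of John disks give the following.

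\begin{corollary}\label{cor:removable}
Every circle homeomorphism is the composition of two weldings of conformally removable curves. Each curve is determined by its welding up to a M\"obius map, has Hausdorff dimension at most $d_0$, and has a side whose Riemann map is $\beta_0$-H\"older. Here $d_0<2$ and $\beta_0>0$ are absolute constants.
\end{corollary}

Theorem \ref{thm:main} controls one side of each curve. In general neither of the other two sides can be controlled as well, and there is no choice of which sides to control.

\begin{proposition}\label{prop:sharp}
Let $\phi=h_2\circ h_1^{-1}$, where $h_j=g_j^{-1}\circ f_j$ is a welding of $\gamma_j$.
\begin{enumerate}[label=(\alph*)]
\item If $\phi$ is not a welding, then neither $\gamma_1$ nor $\gamma_2$ is a quasicircle.
\item If $\phi$ is log-singular and, for each $j$, one of $f_j,g_j$ is H\"older, then neither $g_1$ nor $g_2$ is H\"older.
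\item If $\phi$ is not absolutely continuous, then $\gamma_1$ and $\gamma_2$ are not both rectifiable.
\end{enumerate}
\end{proposition}

By (c), one cannot take $\beta_0=1$. We do not determine the best exponent, and we do not know whether every $\beta_0<1$ is possible.

Theorem \ref{thm:main} rests on a new sufficient condition for welding. Identify $\Sone$ with $\R/\Z$, and measures on it with periodic measures on $\R$. For a circle homeomorphism $h$, let $\nu_h(I)=|h^{-1}(I)|$ be the push-forward of Lebesgue measure. We say that a non-atomic measure $\nu$ is \textit{$M$-balanced}, where $M\geq1$, if
\begin{equation}\label{eq:balanced}
\begin{split}
\min\{\nu(I_1),\nu(I_3)\}&\le M\min\{\nu(I_2),\nu(I_4)\},\\
\min\{\nu(I_2),\nu(I_4)\}&\le M\min\{\nu(I_1),\nu(I_3)\}
\end{split}
\end{equation}
for any four consecutive intervals $I_1,\dots,I_4\subset\R$ of equal length. Quasisymmetry requires all four masses to be comparable, while \eqref{eq:balanced} lets mass concentrate near one point. For example, it allows the germ $h(t)=\operatorname{sign}(t)e^{-1/|t|}$, which corresponds to a cusp.

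\begin{theorem}\label{thm:criterion}
If $\nu_h$ is $M$-balanced, then $h$ is a $C$-John welding, where $C$ depends only on $M$.
\end{theorem}

It thus suffices to balance $\nu_h$ and $\nu_{\phi\circ h}$ together. We can do this for countably many maps.

\begin{theorem}\label{thm:simultaneous}
There is an absolute constant $M_0$ with the following property. For any circle homeomorphisms $\phi_1,\phi_2,\dots$ there is a circle homeomorphism $h$ such that $\nu_{\phi_j\circ h}$ is $4^jM_0$-balanced for every $j$. In particular, every $\phi_j\circ h$ is a John welding.
\end{theorem}

Some of the ideas have precedents. Solving a welding problem by approximation, with modulus estimates supplying equicontinuity, is the method of Lehto, developed further by Astala, Jones, Kupiainen and Saksman \cite{AJKS}. The closest result to Theorem \ref{thm:criterion} that we know is due to Lin and Rohde \cite{LR}, who characterize the laminations of dendrites with John complement. Deroin, Kleptsyn and Navas \cite{DKN} use the distribution function of a single measure to make a countable group of circle homeomorphisms bi-Lipschitz. Theorem \ref{thm:simultaneous} is in the same spirit, but our condition on the measure is not linear.

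To build the measure, we add a little mass wherever \eqref{eq:balanced} might fail. For a non-atomic measure these corrections have infinite total mass. We therefore work first with atomic measures, for which the correction is a contraction in the $\ell^1$ norm of the square roots of the masses. We then show that an atom of a solution can be split by a small perturbation. Baire's theorem gives a solution with no atoms.

The sections are as follows.

\textbf{Section \ref{sec:prelim}:} We collect facts about John disks, conformal maps and weldings.

\textbf{Section \ref{sec:balanced}:} We construct test functions for balanced measures and prove Theorem \ref{thm:criterion}.

\textbf{Section \ref{sec:finding}:} We prove Theorem \ref{thm:simultaneous}, and then Theorem \ref{thm:main}, Corollary \ref{cor:removable} and Proposition \ref{prop:sharp}.

\section{Preliminaries}\label{sec:prelim}

The material in this section is classical. General references are \cite{GM,NV,Po}.

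\subsection{John disks}

\begin{proposition}\label{prop:john}
Let $\Omega$ be a $C$-John disk.
\begin{enumerate}
\item $\partial\Omega$ is conformally removable.
\item Conformal maps of $\D$ onto $\Omega$ are H\"older, with an exponent that depends only on $C$.
\item $\partial\Omega$ has Hausdorff dimension at most $d(C)<2$.
\end{enumerate}
\end{proposition}

Part (1) is due to Jones \cite{Jo}; see also \cite{JS}. For (2), and for the equivalence of the usual definitions of John disks, see \cite{NV} and \cite[Chapter 5]{Po}. Part (3) holds because the John condition makes $\partial\Omega$ porous. These facts are usually stated for bounded domains in the Euclidean metric. A M\"obius map reduces to that case, and it does not affect the exponents because it is almost a similarity at small scales.

\subsection{Distortion estimates}

Let $f\colon\D\to\Omega\subset\C$ be conformal, with $f(0)=0$ and $f'(0)=1$. If $\zeta,\zeta'\in\D$ are at hyperbolic distance at most $\rho$, then
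\begin{equation}\label{eq:koebe}
\dist(f(\zeta),f(\zeta'))\le C(\rho)\dist(f(\zeta),\partial\Omega).
\end{equation}
Indeed, $\C_\infty\setminus\Omega$ contains $\infty$ and a point of $\overline\D$, so it contains a point at distance at least $\pi/4$ from $f(\zeta)$. Rotate this point to $\infty$ and apply Koebe's distortion theorem.

\begin{lemma}\label{lem:lengtharea}
Let $\Psi$ be a Lipschitz function on $\C_\infty$ with Dirichlet integral at most $D$. If $\Psi\ge1/4$ on a continuum $E$ and $\Psi=0$ on a continuum $F$, then
$$\min\{\diam E,\diam F\}\le C(D)\dist(E,F).$$
\end{lemma}

\begin{proof}
Consider circles centered at a point of $E$ nearest to $F$. If the radius $r$ satisfies $\dist(E,F)<r<\frac12\min\{\diam E,\diam F\}$, then the circle meets both sets. By Cauchy--Schwarz, the integral of $|\nabla\Psi|^2$ over it is at least $1/(32\pi r)$. Now integrate in $r$.
\end{proof}

\subsection{Weldings and log-singular homeomorphisms}\label{subsec:weldings}

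A real-analytic circle diffeomorphism is the welding of an analytic curve, by the uniformization theorem. The composition of a welding and a quasisymmetric map, in either order, is a welding, by the measurable Riemann mapping theorem. If $h=g^{-1}\circ f$ is a welding of $\gamma$ and $\iota(z)=1/\bar z$, then $h^{-1}=(\iota f\iota)^{-1}\circ(\iota g\iota)$ is a welding of $\iota(\gamma)$.

Beurling's projection theorem \cite[Chapter III]{GM} gives $|I|\le C_g(\diam g(I))^{1/2}$ for all arcs $I\subset\Sone$, and likewise for $f$. Hence $h$ is H\"older if $f$ is, and $h^{-1}$ is H\"older if $g$ is.

A circle homeomorphism $\phi$ is \textit{log-singular} if, for some Borel set $E$, both $E$ and $\phi(\Sone\setminus E)$ have zero logarithmic capacity. Such maps exist \cite{Bi}, and their inverses are log-singular too. A H\"older circle homeomorphism maps Borel sets of zero capacity to sets of zero capacity, since it pulls back measures of finite energy to measures of finite energy. The circle is not a union of two Borel sets of zero capacity.

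\section{Balanced measures and John weldings}\label{sec:balanced}

In this section $\nu$ is an $M$-balanced probability measure on $\R/\Z$, lifted to $\R$. Positive constants $c,C$ depend only on $M$. We put $p=\log_2(2M)\ge1$ and $\beta=1/p$, and we write $B(x,r)=[x-r,x+r]$.

We first show that two separated masses force mass into every nearby interval.

\begin{lemma}[Separated masses]\label{lem:separated}
Let $A,A',J$ be subintervals of an interval $N$ of length $L$, and suppose that $A$ and $A'$ are at distance at least $L/100$. Then
$$\nu(J)\ge c\,(|J|/L)^p\min\{\nu(A),\nu(A')\}.$$
\end{lemma}

\begin{proof}
Let $\mu$ be the minimum on the right. Divide $N$ into $1000$ equal pieces. Some piece that meets $A$ and some piece that meets $A'$ each have mass at least $\mu/1000$. The distance $s_0$ between their centers lies in $[9L/1000,L]$. Tile $\R$ by consecutive intervals $I_n$ of length $s_0/2$, so that $I_0$ and $I_2$ have these two centers. Then $I_0$ and $I_2$ contain the two pieces, and \eqref{eq:balanced} gives
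$$\min\{\nu(I_n),\nu(I_{n+2})\}\ge M^{-|n|}\mu/1000\qquad(n\in\Z).$$
So every interval of length $s_0$ in the $s_0$-neighborhood of $N$ has mass at least $\mu_0=M^{-1000}\mu/1000$.

Let $s_k=2^{-k}s_0$ and $\mu_k=(2M)^{-k}\mu_0$. We claim that every interval of length $s_k$ in the $s_k$-neighborhood of $N$ has mass at least $\mu_k$. Assume this for $k$, and let $I$ be such an interval for $k+1$. The union of $I$ with either adjacent interval of the same length has mass at least $\mu_k$. If $\nu(I)<\mu_k/2$, then both adjacent intervals have mass at least $\mu_k/2$, and \eqref{eq:balanced} gives $\nu(I)\ge\mu_k/(2M)$. This proves the claim. Apply it with the least $k$ for which $s_k\le|J|$.
\end{proof}

Taking $A=[0,1]$ and $A'=[2,3]$ and using periodicity, we obtain
\begin{equation}\label{eq:lower}
\nu(J)\ge c|J|^p\qquad\text{for all intervals with }|J|\le1.
\end{equation}
In particular, $\nu$ has full support.

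\begin{lemma}[Test functions]\label{lem:test}
For every $x_0\in\R$ and $\mu>0$ there is a compactly supported Lipschitz function $u\colon\C\to[0,1]$ such that:
\begin{enumerate}[label=(\roman*)]
\item $u(x_0)=1$ and $\iint_\C|\nabla u|^2\le C$;
\item $\int_\R u\,d\nu\le11\mu$, and $u|_\R$ has total variation at most $4$;
\item $|u(x)-u(x')|\le C(\nu[x,x']/\mu)^\beta$ for all real $x<x'$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Step 1: choice of a center.} Let $a_0=x_0$ and choose $r_0$ with $\nu(B(a_0,r_0))=\mu$. If $\nu(B(a_n,2r_n))>4\mu$, then one quarter of this interval has mass greater than $\mu$. Shrink that quarter to an interval $B(a_{n+1},r_{n+1})$ of mass $\mu$. Then $r_{n+1}\le r_n/2$ and $|a_{n+1}-a_n|\le2r_n$. Since $\nu$ has no atoms, the process stops, say at $B(a,r_*)$. Put $V(r)=\nu(B(a,r))$ and $R=|a-x_0|$. Then $V$ is an increasing homeomorphism of $[0,\infty)$, and
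$$V(r_*)=\mu,\qquad V(2r_*)\le4\mu,\qquad R\le4r_0.$$

\textit{Step 2: radial cutoffs.} Let $\psi$ equal $1$ on $[0,1/2]$, equal $0$ on $[1,\infty)$, and be linear in between. Suppose that $V(\rho)\ge4\mu$, so that $\rho\ge2r_*$. Define $\rho'$ by $V(\rho')=V(\rho)+\mu$, and let $\lambda$ be the probability measure $dV/\mu$ on $[\rho,\rho']$. For $\theta\in\{1,2\}$ set
$$\chi(z)=\chi_{\rho,\theta}(z)=\int\psi\Big(\frac{|z-a|}{\theta r}\Big)\,d\lambda(r).$$
This is a Lipschitz, non-increasing function of $|z-a|$. It equals $1$ for $|z-a|\le\theta\rho/2$ and $0$ for $|z-a|\ge\theta\rho'$. By scale invariance and Minkowski's inequality, its Dirichlet integral is at most that of $\psi(|z|)$.

We check that $\chi$ satisfies (iii). Suppose first that $x=a+s$ and $x<x'\le a+2s$. Only radii $r\in[s/2,4s]$ contribute to $\chi(x)-\chi(x')$. So, with $w=\lambda([s/2,4s])\le1$,
\begin{equation}\label{eq:chi1}
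|\chi(x)-\chi(x')|\le2w\,\frac{x'-x}{s}.
\end{equation}
Suppose $w>0$ and let $s'=\max\{\rho,s/2\}$. One of the two intervals that form $\{y:s'\le|y-a|\le4s\}$ has mass at least $w\mu/2$. Its distance from $B(a,r_*)$ is at least $s'/2\ge s/4$. Lemma \ref{lem:separated} with $N=B(a,4s)$ gives
\begin{equation}\label{eq:chi2}
\nu[x,x']\ge c\Big(\frac{x'-x}{s}\Big)^pw\mu.
\end{equation}
Since $w\le w^\beta$, these two inequalities prove (iii) for such pairs.

If moreover $x'\ge a+\sqrt2s$, then \eqref{eq:chi1} and \eqref{eq:chi2} give the linear bound $|\chi(x)-\chi(x')|\le C\nu[x,x']/\mu$. Any interval $[x,x']\subset[a,\infty)$ with $x'-a>2(x-a)$ can be divided into at most countably many intervals of this last kind. So the linear bound holds for it too, and this implies (iii) because $0\le\chi\le1$. The same argument applies to the left of $a$, and an interval containing $a$ can be split at $a$.

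\textit{Step 3: definition of $u$.} There are three cases.

Suppose that $V(2R)\le10\mu$. Take $u=\chi_{\rho,1}$, where $V(\rho)=10\mu$. Then $R\le\rho/2$, so $u(x_0)=1$. Also $\nu\{u>0\}\le11\mu$.

Suppose that $V(2R)>10\mu$ and $V(2R)-V(R/2)\le5\mu$. Choose $\rho$ with $V(\rho)=V(R/2)-\mu>4\mu$, so that $\rho'=R/2$, and take $u=\chi_{2R,1}-\chi_{\rho,2}$. The first term is $1$ for $|z-a|\le R$. The second is $0$ for $|z-a|\ge R$ and $1$ for $|z-a|\le\rho$. Hence $0\le u\le1$, $u(x_0)=1$ and $\nu\{u>0\}\le7\mu$.

In these two cases the remaining assertions follow from Step 2.

Finally, suppose that $V(2R)>10\mu$ and $V(2R)-V(R/2)>5\mu$. With $s'=\max\{R/2,2r_*\}$ we have $V(2R)-V(s')>5\mu$. So one of the two intervals that form $\{y:s'\le|y-a|\le2R\}$ has mass at least $\mu$, and its distance from $B(a,r_*)$ is at least $R/4$. By Lemma \ref{lem:separated}, $\nu(J)\ge c(|J|/R)^p\mu$ for every interval $J\subset B(a,2R)$. Take $u(z)=\psi(4|z-x_0|/R)$. This function is $(8/R)$-Lipschitz, and on $\R$ it is supported in $B(x_0,R/4)\subset B(x_0,r_0)\cap B(a,2R)$. Properties (i)--(iii) follow.
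\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $\nu=\nu_h$, let $H\colon\R\to\R$ be a lift of $h$, and write $e(z)=e^{2\pi iz}$. By \eqref{eq:lower}, $|H(t)-H(t')|\le C|t-t'|^\beta$ when $|t-t'|\le1$. Let $H_k$ be the convolution of $H$ with a centered Gaussian of variance $1/k$. The maps $H_k$ satisfy the same H\"older bound, converge uniformly to $H$, and are lifts of real-analytic circle diffeomorphisms $h_k$. Write $h_k=g_k^{-1}\circ f_k$, with $f_k(0)=0$, $f_k'(0)=1$ and $g_k(\infty)=\infty$. After passing to a subsequence, $f_k$ converges locally uniformly to a conformal map $f\colon\D\to\Omega$.

\textit{Step 1: an energy estimate.} Fix $t_0\in\R$ and $0<\mu\le1/4$, and take $u$ from Lemma \ref{lem:test} with $x_0=H(t_0)$. Let $U=u\circ H$ and $U_k=u\circ H_k$, with moduli of continuity $\omega$ and $\omega_k$. Then
$$U(t_0)=1,\qquad\int_\R U\,dt\le11\mu,\qquad\omega(y)\le C(y/\mu)^\beta.$$
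Also $U_k\to U$ uniformly, with supports in a fixed compact set. Extend $U_k$ to the upper half-plane by
$$v_k(t+iy)=(1-y/\mu)_+\,A_k(t,y),\qquad A_k(t,y)=\frac1{2y}\int_{t-y}^{t+y}U_k(s)\,ds.$$
Let $o_k(t,y)$ be the oscillation of $U_k$ on $[t-y,t+y]$. Then $|\nabla A_k|\le2o_k/y$ and $o_k\le\omega_k(2y)$. Since $U_k$ has variation at most $4$, we also have $\int o_k(t,y)\,dt\le8y$. Therefore
$$\iint|\nabla v_k|^2\le C\int_0^\mu\omega_k(2y)\frac{dy}y+\frac2\mu\int_\R U_k\,dt.$$
Now $\omega_k\to\omega$, and $\omega_k(2y)\le C\operatorname{Lip}(u)\,y^\beta$ for all $k$ and $y\le\mu$. By dominated convergence, $\iint|\nabla v_k|^2\le C$ for all large $k$.

Choose $\eta=\eta(M)\in(0,1/2)$ so that $U\ge3/4$ on $B(t_0,2\eta\mu)$. For large $k$ we then have $v_k\ge1/4$ on the box
$$S=\{t+iy:|t-t_0|\le\eta\mu,\ 0\le y\le\eta\mu\}.$$

\textit{Step 2: the John condition.} Define $\Psi_k$ on $\C_\infty$ by $\Psi_k(0)=\Psi_k(\infty)=0$ and
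\begin{align*}
\Psi_k(f_k(e(z)))&=\max_{n\in\Z}v_k(z+n)&&(\operatorname{Im}z\ge0),\\
\Psi_k(g_k(e(z)))&=\max_{n\in\Z}u(z+n)&&(\operatorname{Im}z\le0).
\end{align*}
The two definitions agree on $f_k(\Sone)$, because $v_k(t+n)=u(H_k(t)+n)$. This curve is analytic, so $\Psi_k$ is Lipschitz. By conformal invariance its Dirichlet integral is at most $\iint|\nabla v_k|^2+\iint|\nabla u|^2$, which is at most $C$ for large $k$.

For large $k$ we have $\Psi_k\ge1/4$ on $f_k(e(S))$. We also have $\Psi_k=0$ on $f_k(\{|\zeta|\le e^{-2\pi\mu}\})$, a set of diameter at least $c$ by Koebe's theorem. Since all spherical diameters are at most $\pi$, Lemma \ref{lem:lengtharea} gives
$$\diam f_k(e(S))\le C\dist\big(f_k(e(t_0+i\eta\mu)),\,f_k(e(t_0+i\mu))\big)$$
for large $k$. The two points of $\D$ that appear here are at hyperbolic distance at most $\log(1/\eta)$. So by \eqref{eq:koebe},
\begin{equation}\label{eq:john}
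\limsup_{k\to\infty}\,\diam f_k(e(S))\le C\dist\big(f(e(t_0+i\eta\mu)),\partial\Omega\big).
\end{equation}
The right side tends to $0$ with $\mu$, and $e(S)$ is a neighborhood of $e(t_0)$ in $\overline\D$. Thus $\{f_k\}$ is spherically equicontinuous at every point of $\overline\D$. Consequently $f$ extends continuously, and $f_k\to f$ uniformly on $\overline\D$. From \eqref{eq:john} we get
\begin{equation}\label{eq:radial}
\diam f([r\zeta,\zeta])\le C\dist(f(r\zeta),\partial\Omega)\qquad(\zeta\in\Sone)
\end{equation}
for $e^{-\pi\eta/2}\le r<1$. For smaller $r$ the distance on the right is at least $c$, so \eqref{eq:radial} holds for all $0\le r<1$. This is the John condition, with images of radii as the arcs.

\textit{Step 3: the limit is a Jordan curve.} On $\Sone$, the maps $g_k=f_k\circ h_k^{-1}$ converge uniformly to $f\circ h^{-1}$. By Koebe's theorem, $|1/g_k|\le4$ on $\D^*$. By the maximum principle, $g_k$ converges uniformly on $\overline{\D^*}$ to a map $g$ with $g\circ h=f$ on $\Sone$. Since $f(\Sone)=\partial\Omega$ is not a point, $g$ is not constant. By Hurwitz's theorem it is conformal on $\D^*$.

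Let $\Phi_k=f_k$ on $\overline\D$, and let $\Phi_k(r\zeta)=g_k(rh_k(\zeta))$ for $r\ge1$ and $\zeta\in\Sone$. These homeomorphisms of $\C_\infty$ converge uniformly to the map $\Phi$ built in the same way from $f,g,h$. The fibers of $\Phi$ are connected. To see this, let $\Phi(z)=\Phi(z')=w$, and let $D_k$ be the closed disk about $w$ of radius $\sup\dist(\Phi_k,\Phi)$. The continua $\Phi_k^{-1}(D_k)$ contain $z$ and $z'$, and a subsequence converges in the Hausdorff metric to a continuum in $\Phi^{-1}(w)$.

Off $\Sone$ the map $\Phi$ is locally injective. So a fiber with more than one point lies in $\Sone$ and contains an arc. Then $1/f$, which is bounded and holomorphic in $\{1/2<|\zeta|<1\}$, is constant on that arc. By Schwarz reflection this is impossible. Thus $\Phi$ is a homeomorphism of $\C_\infty$. The maps $f$ and $g$ are Riemann maps of the two sides of the Jordan curve $\Phi(\Sone)$, and $h=g^{-1}\circ f$.
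\end{proof}

\section{Finding balanced measures. Proof of the main theorem}\label{sec:finding}

Fix circle homeomorphisms $\phi_1,\phi_2,\dots$. We look for a non-atomic probability measure $\nu$ on $\R/\Z$ such that every $(\phi_j)_*\nu$ is balanced. We first reduce this to countably many inequalities, using the familiar device of two dyadic grids shifted by $1/3$.

For $j\ge1$ and $\vartheta\in\{0,1/3\}$, let $\mathcal D_{j,\vartheta}$ be the tree of arcs
$$Q=\phi_j^{-1}\big(\vartheta+[i2^{-n},(i+1)2^{-n})\big),\qquad n\ge0,\quad0\le i<2^n.$$
We call $n$ the generation of $Q$. If $n\ge1$ and $Q'$ is the sibling of $Q$, put
$$b_Q(\nu)=\min\{\nu(Q),\nu(Q')\}.$$
For the root, let $b_Q(\nu)$ be the total mass of $\nu$. A \textit{target} of $Q$ is the interior $P$ of an arc of generation $n+5$ in the same tree, such that $\phi_j(P)$ is at distance at most $2^{7-n}$ from $\phi_j(Q)$. Each $Q$ has at most $K=10^4$ targets.

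\begin{lemma}[Dyadic reduction]\label{lem:dyadic}
Let $\nu$ be a non-atomic probability measure and let $0<\eps\le1$. Suppose that $\nu(P)\ge\eps\,b_Q(\nu)$ for every $Q$ in $\mathcal D_{j,0}$ or $\mathcal D_{j,1/3}$ and every target $P$ of $Q$. Then $(\phi_j)_*\nu$ is $(32/\eps)$-balanced.
\end{lemma}

\begin{proof}
We may assume that $\phi_j$ is the identity. Let $I,I'\subset\R$ be intervals of length $s$ and mass at least $\mu$, separated by a gap of length $s$. Let $J$ be an interval of length $s$ adjacent to one of them. We must show that $\nu(J)\ge\eps\mu/32$.

If $s\ge1/9$, then $\mu\le s+1\le10s$. The interval $J$ contains at least $32s-2\ge10s$ disjoint lifts of targets of a root. Hence $\nu(J)\ge\eps\mu$.

If $s<1/9$, choose $n\ge0$ with $9s<2^{-n}\le18s$. The endpoints of generation $n$ of the two grids are at mutual distances at least $2^{-n}/3>3s$. So in one of the grids, a single interval of generation $n$ contains $I\cup I'$. Its $32$ descendants of generation $n+5$ are shorter than $s$, and none of them meets both $I$ and $I'$. Hence two different descendants have mass at least $\mu/32$. They lie in two siblings $Q,Q'$ of some generation between $n+1$ and $n+5$, so $b_Q(\nu)\ge\mu/32$. The targets of $Q$ have length at most $9s/32$. Every point of $J$ is within $19s<2^7|Q|$ of $Q$. Thus $J$ contains a target of $Q$.
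\end{proof}

The next estimate is the reason for working with square roots of masses. We write $\ell^1_+$ for the set of non-negative summable sequences.

\begin{lemma}[Square-root estimate]\label{lem:lipschitz}
Fix countably many points $x_i\in\R/\Z$, and put $\nu_v=\sum_iv_i^2\delta_{x_i}$ for $v\in\ell^1_+$. For each tree $\mathcal D=\mathcal D_{j,\vartheta}$,
$$\sum_{Q\in\mathcal D}\Big|\sqrt{b_Q(\nu_v)}-\sqrt{b_Q(\nu_w)}\Big|\le8\|v-w\|_1.$$
\end{lemma}

\begin{proof}
It suffices to consider finitely many generations. By continuity and the triangle inequality, it then suffices to vary one coordinate $t=v_i$. Each $\sqrt{b_Q(\nu_v)}$ is a non-decreasing $1$-Lipschitz function of $t$. We show that the sum of the derivatives is at most $8$ for almost every $t>0$.

The root contributes at most $1$. A pair of siblings contributes only if one of them, say $Q$, contains $x_i$ and satisfies $\nu_v(Q)\le\nu_v(Q')$. The pair then contributes at most $2t/\sqrt{\nu_v(Q)}$. These arcs $Q$ are nested and have mass at least $t^2$. The mass at least doubles from each one to the next larger one, because the larger one contains $Q\cup Q'$. So the sum is at most $1+2\sum_{n\ge0}2^{-n/2}<8$.
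\end{proof}

Let $\mathcal A$ be the countable set of all $\alpha=(j,\vartheta,Q,P)$, where $Q\in\mathcal D_{j,\vartheta}$ and $P$ is a target of $Q$. We write $j_\alpha,Q_\alpha,P_\alpha$ for the entries of $\alpha$, and we put $b_\alpha=b_{Q_\alpha}$ and $\eps_\alpha=(32K)^{-2}4^{-j_\alpha}$. Our goal is a non-atomic probability measure with
\begin{equation}\label{eq:goal}
\nu(P_\alpha)\ge\tfrac12\eps_\alpha b_\alpha(\nu)\qquad\text{for all }\alpha\in\mathcal A.
\end{equation}
By Lemma \ref{lem:lipschitz}, for each $j$,
\begin{equation}\label{eq:contraction}
\sum_{j_\alpha=j}\Big|\sqrt{\eps_\alpha b_\alpha(\nu_v)}-\sqrt{\eps_\alpha b_\alpha(\nu_w)}\Big|\le2^{-j-1}\|v-w\|_1.
\end{equation}

Let $Z$ be the countable set of endpoints of arcs in the trees. Fix distinct points $z_\alpha\in P_\alpha\setminus Z$. Let $F\subset\mathcal A$ be finite, and let $\sigma$ be a finitely supported non-negative measure with no mass on $Z\cup\{z_\alpha:\alpha\notin F\}$. Consider the equation
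\begin{equation}\label{eq:fixed}
\nu=\sigma+\sum_{\alpha\notin F}\eps_\alpha b_\alpha(\nu)\,\delta_{z_\alpha}.
\end{equation}
For $\nu=\sigma+\sum_{\alpha\notin F}v_\alpha^2\delta_{z_\alpha}$, it reads $v=Tv$, where $(Tv)_\alpha=\sqrt{\eps_\alpha b_\alpha(\nu)}$. Put $\|\sigma\|=\sum_x\sqrt{\sigma(\{x\})}$. By \eqref{eq:contraction}, $T$ is a $\frac12$-contraction of $\ell^1_+$, and $\|Tv\|_1\le\frac12(\|\sigma\|+\|v\|_1)$. So there is exactly one solution with $v\in\ell^1_+$, and it satisfies $\|v\|_1\le\|\sigma\|$. We denote this measure by $\nu[F,\sigma]$.

By uniqueness, $\nu[F,c\sigma]=c\,\nu[F,\sigma]$ for $c>0$. By \eqref{eq:contraction}, $\nu[F,\sigma]$ depends continuously, in total variation, on the masses of the atoms of $\sigma$. Since $v=\lim T^n0$ and each $b_\alpha$ is monotone,
\begin{equation}\label{eq:monotone}
\nu[F,\sigma']\ge\nu[F,\sigma]+(\sigma'-\sigma)\qquad\text{whenever }\sigma'\ge\sigma.
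\end{equation}

Let $\mathcal S$ be the set of probability measures $\nu[F,\sigma]$ for which the inequality in \eqref{eq:goal} holds strictly for every $\alpha\in F$. Taking $F=\emptyset$ and scaling $\sigma$ shows that $\mathcal S$ is not empty. By \eqref{eq:fixed}, every measure in $\mathcal S$ satisfies \eqref{eq:goal}.

\begin{lemma}[Splitting an atom]\label{lem:split}
Let $\nu\in\mathcal S$ have an atom of mass $m$ at $x$. Then there are $\nu_k\in\mathcal S$ that converge weakly to $\nu$ and satisfy $\limsup_k\nu_k(\{y_k\})\le m/2$ whenever $y_k\to x$.
\end{lemma}

\begin{proof}
Write $\nu=\nu[F,\sigma]$. If $x=z_\alpha$ with $\alpha\notin F$, add $\alpha$ to $F$ and $m\delta_x$ to $\sigma$. This does not change $\nu$. The new strict inequality holds because $\nu(P_\alpha)\ge m=\eps_\alpha b_\alpha(\nu)>0$. We may therefore assume that $\sigma=\sigma_0+m\delta_x$ with $\sigma_0(\{x\})=0$.

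Choose points $x_k\to x$ that avoid $Z$, the points $z_\alpha$ and the support of $\sigma$. The total mass of $\nu[F,\sigma_0+c(\delta_x+\delta_{x_k})]$ is continuous in $c$. By \eqref{eq:monotone}, it is less than $1$ at $c=0$ and greater than $1$ at $c=m$. So it equals $1$ at some $c_k\in(0,m)$. Put
$$\sigma_k=\sigma_0+c_k(\delta_x+\delta_{x_k}),\qquad\nu_k=\nu[F,\sigma_k]=\sigma_k+\sum_{\alpha\notin F}(v^k_\alpha)^2\delta_{z_\alpha}.$$
There is a constant $L$ with $\|v^k\|_1\le\|\sigma_k\|\le L$ for all $k$. After passing to a subsequence, $\nu_k\to\nu^*$ weakly and $v^k\to v^*\in\ell^1_+$ coordinatewise.

\textit{Step 1: mass can escape only to $x$.} We claim that for every open neighborhood $W$ of $x$ and every $n$ there is a finite set $G\subset\mathcal A$ with
\begin{equation}\label{eq:tight}
\sum_{\alpha\notin F\cup G,\ z_\alpha\notin W}v^k_\alpha\le3L2^{-n}\qquad\text{for all }k.
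\end{equation}
Let $T_k$ be the contraction associated with $(F,\sigma_k)$. Define $\widetilde T_k$ by replacing with $0$ those coordinates of $T_kv$ for which $j_\alpha>n$. It is also a $\frac12$-contraction, and $\|\widetilde T_kv^k-v^k\|_1\le L2^{-n}$ by \eqref{eq:contraction}. It follows that
\begin{equation}\label{eq:iterate}
\|\widetilde T_k^{\,n}0-v^k\|_1\le3L2^{-n}.
\end{equation}

Let $X_i$ be the set of points that are, for some $k$, atoms of the measure $\sigma_k+\sum_\alpha(\widetilde T_k^{\,i}0)_\alpha^2\delta_{z_\alpha}$. We show by induction that $X_i$ has no accumulation point other than $x$. This is clear for $i=0$. Suppose that $X_{i+1}$ accumulates at $y\ne x$. Then there is a sequence of distinct indices $\alpha$, with $j_\alpha\le n$ and $z_\alpha\to y$, such that each $b_\alpha$ is positive at some measure carried by $X_i$. The generations of the arcs $Q_\alpha$ tend to infinity. Since $\phi_1^{-1},\dots,\phi_n^{-1}$ are uniformly continuous, $Q_\alpha$ and its sibling shrink to $y$. These two disjoint arcs both meet $X_i$. So $X_i$ accumulates at $y$, contrary to the induction hypothesis.

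Hence $G=\{\alpha:z_\alpha\in X_n\setminus W\}$ is finite, and \eqref{eq:tight} follows from \eqref{eq:iterate}.

\textit{Step 2: the limit is $\nu$.} By \eqref{eq:tight}, outside any neighborhood of $x$ the measures $\nu_k$ converge in total variation to $\sigma_0+\sum(v^*_\alpha)^2\delta_{z_\alpha}$. Therefore, for some $m^*\ge0$,
$$\nu^*=\sigma_0+m^*\delta_x+\sum_{\alpha\notin F}(v_\alpha^*)^2\delta_{z_\alpha}.$$
This measure has no mass on $Z$, so $b_\alpha(\nu_k)\to b_\alpha(\nu^*)$ for every $\alpha$. Thus $(v^*_\alpha)^2=\eps_\alpha b_\alpha(\nu^*)$ for $\alpha\notin F$, which means that $\nu^*=\nu[F,\sigma_0+m^*\delta_x]$. Both $\nu$ and $\nu^*$ have mass $1$, so \eqref{eq:monotone} forces $m^*=m$. Hence $\nu^*=\nu$. Since targets are open, the finitely many strict inequalities indexed by $F$ persist, and $\nu_k\in\mathcal S$ for large $k$.

\textit{Step 3: the atoms near $x$.} By weak convergence, $\limsup\nu_k(Y_k)\le m$ for any Borel sets $Y_k$ that shrink to $x$. In particular, $\limsup c_k\le m/2$. It remains to consider atoms at points $z_{\alpha_k}\to x$ with $\alpha_k\notin F$. These points differ from $x$, so $\alpha_k$ leaves every finite set. The mass of such an atom is at most $\eps_{\alpha_k}\nu_k(Q_{\alpha_k})$. Along a subsequence on which $j_{\alpha_k}\to\infty$, this tends to $0$. Along a subsequence on which $j_{\alpha_k}$ is bounded, $Q_{\alpha_k}$ shrinks to $x$, and the upper limit is at most $m/2$ because $\eps_\alpha\le1/2$.
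\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simultaneous}]
The weak closure $\overline{\mathcal S}$ is a non-empty compact metrizable space. Let $a(\nu)=\max_x\nu(\{x\})$, which is an upper semicontinuous function on it. We claim that $\eta=\inf_{\mathcal U\cap\mathcal S}a$ is zero for every non-empty open set $\mathcal U\subset\overline{\mathcal S}$.

Suppose that $\eta>0$, and call an atom \textit{large} if its mass is at least $\eta$. The open set $\mathcal U'=\{\nu\in\mathcal U:a(\nu)<2\eta\}$ meets $\mathcal S$. Choose $\nu\in\mathcal U'\cap\mathcal S$ with the least possible number $N$ of large atoms. Then $N\ge1$. Apply Lemma \ref{lem:split} at a large atom $x$. For large $k$ we have $\nu_k\in\mathcal U'$, so $\nu_k$ has at least $N$ large atoms. Along a subsequence, $N$ of them converge, and their limits are large atoms of $\nu$. These limits are distinct, because $a(\nu)<2\eta$. None of them is $x$, because $\nu(\{x\})/2<\eta$. So $\nu$ has at least $N+1$ large atoms, a contradiction.

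The sets $\{a<1/n\}$ are therefore open and dense in $\overline{\mathcal S}$. By Baire's theorem there is a non-atomic $\nu\in\overline{\mathcal S}$. Every arc has $\nu$-null boundary, so \eqref{eq:goal} passes to the limit. By Lemma \ref{lem:dyadic}, $(\phi_j)_*\nu$ is $4^jM_0$-balanced, with $M_0=64(32K)^2$. By \eqref{eq:lower}, $\nu$ has full support. The inverse of its distribution function is a circle homeomorphism $h$ with $\nu_h=\nu$, and $\nu_{\phi_j\circ h}=(\phi_j)_*\nu$. The last assertion follows from Theorem \ref{thm:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:removable}]
Apply Theorem \ref{thm:simultaneous} with $\phi_1$ the identity and $\phi_j=\phi$ for $j\ge2$. Put $h_1=h$ and $h_2=\phi\circ h$, so that $\phi=h_2\circ h_1^{-1}$. Both $\nu_{h_1}$ and $\nu_{h_2}$ are $16M_0$-balanced. By Theorem \ref{thm:criterion}, $h_1$ and $h_2$ are $C_0$-John weldings of curves $\gamma_1$ and $\gamma_2$, with $C_0$ absolute.

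The factors $h_2$ and $h_1^{-1}$ are weldings of $\gamma_2$ and $\iota(\gamma_1)$. Since $\iota$ is a spherical isometry, both curves bound $C_0$-John disks, and Proposition \ref{prop:john} applies to them. Finally, suppose that $g^{-1}\circ f=\tilde g^{-1}\circ\tilde f$ are two realizations of one welding and that $f(\Sone)$ is removable. Then $\tilde f\circ f^{-1}$ and $\tilde g\circ g^{-1}$ form a homeomorphism of $\C_\infty$ that is conformal off $f(\Sone)$. It is therefore a M\"obius map.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
We use the facts in Section \ref{subsec:weldings}.

(a) If $\gamma_j$ is a quasicircle, then $h_j$ and $h_j^{-1}$ are quasisymmetric. So $\phi$ is the composition of a welding and a quasisymmetric map, and is itself a welding.

(b) Let $E$ and $E'=\phi(\Sone\setminus E)$ have zero capacity. Suppose that $g_1$ is H\"older, so that $h_1^{-1}$ is H\"older. If $f_2$ is H\"older, then so is $\phi$, and $\Sone=\phi(E)\cup E'$ is a union of two sets of zero capacity. If $g_2$ is H\"older, the same is true of $\Sone=h_1^{-1}(E)\cup h_2^{-1}(E')$. Both are impossible, so $g_1$ is not H\"older. For $g_2$, apply this argument to $\phi^{-1}=h_1\circ h_2^{-1}$.

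(c) By the theorem of F. and M. Riesz \cite[Chapter 6]{Po}, the harmonic measure of either side of a rectifiable Jordan curve has the same null sets as arc length. If both curves are rectifiable, then $h_1^{-1}$ and $h_2$ preserve null sets, and $\phi$ is absolutely continuous.
\end{proof}

\end{document}
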